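\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Adaptive One-Sided Testing of Intersecting Families\\ with $2^{\tO(n^{1/4})}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A function $f:\cube\to\{0,1\}$ is intersecting if no two sets in $f^{-1}(1)$ are disjoint. Chen-De-Li-Nadimpalli-Servedio (ITCS 2024) showed that, for a small constant proximity parameter, the non-adaptive one-sided query complexity of testing this property is $2^{\widetilde{\Theta}(\sqrt n)}$. We give an adaptive one-sided tester that makes $2^{\tO(n^{1/4})}$ queries. The same bound holds for $k$-monotonicity, for every constant $k$, and for monotonicity in the presence of any number of erasures.
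\end{abstract}

\section{Introduction}

Identify $\cube$ with the subsets of $[n]$. We write $\preceq$ for inclusion, $|x|$ for the size of $x$, and $\bar x$ for its complement. A function $f:\cube\to\{0,1\}$ is \emph{intersecting} if there are no $x\preceq\bar y$ with $f(x)=f(y)=1$. It is \emph{$k$-monotone} if there are no $x_1\preceq\dots\preceq x_{k+1}$ on which it takes the values $1,0,1,\dots$ in this order. The case $k=1$ is monotonicity. We call $f$ $\eps$-far from a property if at least $\eps2^n$ of its values must be changed to obtain the property. A tester receives $\eps$ and query access to $f$. With probability at least $2/3$, it must accept if $f$ has the property and reject if $f$ is $\eps$-far from it. The tester is \emph{one-sided} if it never rejects a function with the property, and \emph{non-adaptive} if it chooses all queries before seeing any answer. In the \emph{erasure-resilient} model of Dixit et al.~\cite{DRTV18}, some values of $f$ are replaced by $\bot$. The tester must then accept if some completion of $f$ has the property, and reject if every completion is $\eps$-far from it.

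Monotonicity has a one-sided, non-adaptive tester with $\tO(\sqrt n/\eps^2)$ queries~\cite{KMS18}. Its closest relatives appear to be far harder. In this discussion, let $\eps$ be a small constant. Canonne et al.~\cite{CGGKW17} introduced the problem of testing $k$-monotonicity. Grigorescu-Kumar-Wimmer~\cite{GKW19} proved that, for constant $k\ge2$, one-sided non-adaptive testers need $2^{\Omega(\sqrt n)}$ queries. Pallavoor-Raskhodnikova-Waingarten~\cite{PRW22} proved a non-adaptive lower bound of $2^{n^{\Omega(1)}}$ for erasure-resilient monotonicity testing (with subconstant $\eps$).

Chen-De-Li-Nadimpalli-Servedio (henceforth CDLNS) initiated the study of testing intersecting families~\cite{CDLNS24}. They gave a one-sided, non-adaptive tester with $n^{O(\sqrt n)}$ queries, and a nearly matching lower bound of $2^{\Omega(\sqrt n)}$ for such testers. For two-sided non-adaptive testers, they proved a lower bound of $2^{\Omega(n^{1/4})}$.

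In all three problems, a violation may consist of points at distance about $\sqrt n$, with no violation in between. The best one-sided testers we know of in the literature search exhaustively to that distance, which costs $2^{\widetilde{\Theta}(\sqrt n)}$ queries. None of the lower bounds above applies to adaptive testers.

\noindent
The natural question is whether adaptivity can lower the exponent $1/2$.

\subsection{Results}

We show that it can, for all three problems.

\begin{theorem}\label{thm:intro}
There are adaptive, one-sided testers
\begin{enumerate}[noitemsep]
\item for intersectingness, with $2^{O(n^{1/4}\eps^{-5/4}\log(n/\eps))}$ queries;
\item for $k$-monotonicity, with $2^{O(k^{13/4}n^{1/4}\eps^{-5/4}\log(nk/\eps))}$ queries;
\item for monotonicity with any number of erasures, with $2^{O(n^{1/4}\eps^{-5/4}\log(n/\eps))}$ queries.
\end{enumerate}
\end{theorem}

Together with the lower bounds of \cite{CDLNS24,GKW19}, this shows that adaptivity saves a superpolynomial factor in one-sided testing of intersectingness, and of $k$-monotonicity for every constant $k\ge2$. For constant $\eps$, our exponent is the one that CDLNS showed to be necessary for non-adaptive testers even with two-sided error.

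We do not prove that the exponent $1/4$ is optimal for adaptive testers, and a bound polynomial in $n$ is not ruled out. For $\eps$ below about $n^{-1/5}$, the tester of CDLNS remains better. Our bounds concern queries, not running time.

\section{Preliminaries}

We assume $n\ge2$. For real functions on $\cube$, let $\ip uv=\E[uv]$, $\|u\|^2=\ip uu$ and $\|u\|_1=\E|u|$, with expectations over a uniform point. For a matrix $B$, $\|B\|$ is the operator norm and $B^*$ is the transpose. Let $\chi_i(x)=2x_i-1$ and $D_ig(x)=(g(x^{i\to1})-g(x^{i\to0}))/2$. A real function $g$ is monotone if $D_ig\ge0$ for all $i$. The noise operator $T_\rho$ multiplies the Fourier coefficients of degree $d$ by $\rho^d$. For $\rho\in[0,1]$, it is a doubly stochastic matrix.

An \emph{edge function} is a tuple $w=(w_1,\dots,w_n)$ of real functions in which $w_i$ does not depend on $x_i$. We view $w_i(x)$ as a value on the edge through $x$ in direction $i$, and set $\|w\|^2=\sum_i\|w_i\|^2$. A \emph{flow} is a non-negative edge function. Flows run upwards, so the net amount entering $x$ is the value at $x$ of
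\[
\partial w:=\sum_i\chi_iw_i .
\]
We have $\ip{\partial w}{g}=\sum_i\ip{w_i}{D_ig}$ and $\sum_i\|D_ig\|^2=\sum_S|S|\hat g(S)^2$. Hence, with $T_\rho$ applied to each $w_i$ in the last identity,
\begin{equation}\label{eq:div}
\|\partial\|\le\sqrt n,\qquad \|T_\rho\partial\|^2\le\max_{d}\, d\rho^{2d},\qquad T_\rho\partial w=\rho\,\partial(T_\rho w).
\end{equation}

Our main tool is the dual form of the directed Poincar\'e inequality of Fei and Ferreira Pinto Jr.~\cite{FF25}, which builds on \cite{Fer24}. We include a proof. The sign argument in it is adapted from their work.

\begin{lemma}\label{lem:dp}
Every $\sigma:\cube\to\mathbb R$ can be written as $\sigma=\partial w-g$, where $w$ is a flow, $g$ is monotone, $\|w\|\le\|\sigma\|$ and $\|g\|^2=-\ip\sigma g$.
\end{lemma}
\begin{proof}
For $\kappa>0$, let $w$ minimize $\|\partial w-\sigma\|^2+\kappa\|w\|^2$ over all flows, and let $g=\partial w-\sigma$. Optimality gives $\kappa w_i=\max(-D_ig,0)$. For $i\ne j$, we have $\ip{\chi_iw_i}{\chi_jw_j}=\E[D_jw_i\cdot D_iw_j]$. At every point, each of $D_jw_i$ and $D_iw_j$ is zero or has the sign of $-D_iD_jg$. So these inner products are non-negative, and $\|\partial w\|\ge\|w\|$. Also $\ip g{\partial w}=-\kappa\|w\|^2\le0$, which gives $\|\sigma\|\ge\|\partial w\|\ge\|w\|$.

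Now let $\kappa\to0$ along a sequence on which $w$ converges. In the limit, $D_ig\ge0$ for all $i$ and $\ip g{\partial w}=0$. The latter gives $\ip\sigma g=-\|g\|^2$.
\end{proof}

We also use Nesterov's accelerated gradient method~\cite{Nes83}, in the form given by Tseng~\cite{Tse08}. Let $F$ be a convex function on a Euclidean space, with an $L$-Lipschitz gradient. Let $\Pi$ be the projection onto a closed convex set $\mathcal Z$ that contains $0$. Put $\gamma_0=1$, and define $\gamma_s\in(0,1)$ by $(1-\gamma_s)/\gamma_s^2=1/\gamma_{s-1}^2$. Starting from $z_0=v_0=0$, let
\begin{equation}\label{eq:agd}
y_s=(1-\gamma_s)z_s+\gamma_sv_s,\quad
v_{s+1}=\Pi\Big(v_s-\frac{\nabla F(y_s)}{\gamma_sL}\Big),\quad
z_{s+1}=(1-\gamma_s)z_s+\gamma_sv_{s+1}.
\end{equation}

\begin{lemma}\label{lem:agd}
For all $t\ge1$ and $u\in\mathcal Z$, we have $z_t\in\mathcal Z$ and $F(z_t)\le F(u)+2L\|u\|^2/(t+1)^2$.
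\end{lemma}
\begin{proof}
The first claim follows from convexity of $\mathcal Z$. Let $\ell\le F$ be the tangent of $F$ at $y_s$. Since $z_{s+1}-y_s=\gamma_s(v_{s+1}-v_s)$,
\[
F(z_{s+1})\le(1-\gamma_s)\ell(z_s)+\gamma_s\big[\ell(v_{s+1})+\tfrac{\gamma_sL}2\|v_{s+1}-v_s\|^2\big].
\]
The point $v_{s+1}$ minimizes the bracket over $\mathcal Z$. By strong convexity, the bracket is at most $\ell(u)+\frac{\gamma_sL}2(\|u-v_s\|^2-\|u-v_{s+1}\|^2)$. Therefore
\[
\frac{F(z_{s+1})-F(u)}{\gamma_s^2}\le\frac{1-\gamma_s}{\gamma_s^2}\big(F(z_s)-F(u)\big)+\frac L2\big(\|u-v_s\|^2-\|u-v_{s+1}\|^2\big).
\]
Sum over $s<t$. The recursion gives $1/\gamma_s\ge1/\gamma_{s-1}+1/2$, so $\gamma_{t-1}\le2/(t+1)$.
\end{proof}

The last lemma is a standard consequence of matrix concentration.

\begin{lemma}\label{lem:sparse}
Let $B$ be a non-negative $N\times N$ matrix with row and column sums at most $3$, where $N\ge2$, and let $\eta\in(0,1)$. There is a non-negative matrix $\widetilde B$, supported inside the support of $B$, with $\|B-\widetilde B\|\le\eta$ and with $O(\eta^{-2}\log N)$ non-zero entries in each row and column.
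\end{lemma}
\begin{proof}
Let $\Delta=C\eta^{-2}\log N$ for a large constant $C$. Independently keep each non-zero entry $b$ with probability $p=\min(1,\Delta b)$, and rescale it to $b/p$. Each centered entry is bounded by $1/\Delta$, and the variances in any row or column sum to at most $3/\Delta$. By the matrix Bernstein inequality \cite[Theorem 1.6]{Tro12},
\[
\Pr[\|B-\widetilde B\|>\eta]\le2N\exp\Big(-\frac{\eta^2/2}{3/\Delta+\eta/(3\Delta)}\Big)<\frac12 .
\]
By the Chernoff bound, with probability more than $1/2$ every row and column keeps at most $6\Delta$ entries.
\end{proof}

\paragraph{Idea.} If there are many disjoint violations, then mass can be routed upwards from one set of points to another. (For the role of routing in monotonicity testing, see \cite{CS25}.) Finding such a routing is a convex problem, and accelerated methods apply to it, as they do to maximum flow~\cite{LRS13}. Following Parnas and Ron~\cite{PR07}, we can simulate $t$ iterations at a single edge with $n^{O(t)}$ queries. The number of iterations needed is about $\|\partial\|=\sqrt n$, so this alone gains nothing.

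Applying noise of rate about $1/\sqrt n$ to the flow lowers the norm to $n^{1/4}$. But the smoothed flow starts at noisy copies of our points, and a noisy copy need not lie above the original. We therefore blur the sets by short random \emph{upward} moves. These respect the order, and they smooth as well as noise does. Monotone functions barely notice them, for the same reason that they have total influence $O(\sqrt n)$~\cite{BT96}. Lemma~\ref{lem:dp} turns this fact into a flow between the blurred sets. Adaptivity is used only at the end, when a random walk follows the computed flow from one end of a violation to the other.

\section{Tester}

Let $A_1,\dots,A_m\subseteq\cube$ be given by membership oracles, where $m\ge2$, and let $\eps\in(0,1)$.

\begin{definition}
A \emph{chain} is a sequence $x_1\preceq\dots\preceq x_m$ with $x_j\in A_j$ for all $j$. The sets are \emph{$\eps$-linked} if there is a collection of at least $\eps2^n$ chains in which, for every $j$, the $j$th points are distinct.
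\end{definition}

Our algorithm searches for a chain. With $c$ a sufficiently small positive absolute constant, set
\[
\tau=\frac{c\eps}m,\qquad\theta=\frac\tau{\sqrt n},\qquad\delta=\frac{\theta\tau}{\sqrt\eps},\qquad\lambda=\frac\eps{64m},\qquad L=\frac{100}\delta,\qquad t=\Big\lceil\frac{1000m}{\sqrt{\delta\eps}}\Big\rceil .
\]
Note that $t=O(m^2n^{1/4}\eps^{-5/4})$. Write $T$ for $T_{1-\delta}$.

\paragraph{The operators.} Upward moves are described by the matrix
\[
U(y,x)=\theta^{|y|-|x|}(1+\theta)^{-n/2}\ \text{ if }x\preceq y,\qquad U(y,x)=0\ \text{ otherwise}.
\]
For $h(x)=(1+\theta)^{|x|-n/2}$, we have $U\one=h$ and $U^*\one=1/h$. Let $W$ be the set of $x$ with $\big||x|-n/2\big|\le1/\theta$, and let $U_0$ be $U$ with all entries outside $W\times W$ set to zero. The row and column sums of $U_0$ are at most $e$. Let $\tU$ be obtained from $U_0$ by Lemma~\ref{lem:sparse} with $\eta=\tau$. Then $\|\tU\|\le4$.

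Let $\tT$ be obtained by Lemma~\ref{lem:sparse}, with $\eta=\tau/\sqrt n$, from the operator $T$ on $n-1$ variables. For an edge function $w$, define $Sw$ by $(Sw)_i=(1-\delta)\tT w_i$. If $w$ is a flow, so is $Sw$. By \eqref{eq:div},
\begin{equation}\label{eq:S}
\|\partial Sw-T\partial w\|\le\tau\|w\|\qquad\text{and}\qquad\|\partial S\|\le2\delta^{-1/2}.
\end{equation}
None of these matrices depends on the input sets.

\paragraph{The program.} A point $z$ consists of functions $\alpha_1,\dots,\alpha_m$ and edge functions $w^1,\dots,w^{m-1}$. Its squared norm is the sum of their squared norms. Let $\mathcal Z$ be the set of points in which $0\le\alpha_j\le\one_{A_j}$ for all $j$ and every $w^j$ is a flow. Define
\[
r_j=\tU\alpha_j+\partial Sw^j-\tU^*\alpha_{j+1}\quad(1\le j<m),\qquad
F(z)=\frac12\sum_{j<m}\|r_j\|^2-\lambda\,\E[\alpha_1].
\]
The linear map $z\mapsto(r_j)_j$ has norm at most $8+2\delta^{-1/2}\le10\delta^{-1/2}$. So $F$ is convex and its gradient is $L$-Lipschitz.

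\paragraph{The network.} Each $z\in\mathcal Z$ defines an acyclic network with non-negative edge loads. For every $x\in\cube$, it has a \emph{station} $(j,x)$ for each $j\le m$, and a \emph{junction} $[j,x]$ for each $j<m$. The edges are as follows, and those of load zero are omitted.
\begin{itemize}[noitemsep]
\item $(j,a)\to[j,x]$, with load $\tU(x,a)\,\alpha_j(a)$.
\item $[j,x^{i\to0}]\to[j,x^{i\to1}]$, with load $(Sw^j)_i(x)$.
\item $[j,y]\to(j+1,b)$, with load $\tU(b,y)\,\alpha_{j+1}(b)$.
\end{itemize}
Let $\inn(v)$ and $\out(v)$ be the total load entering and leaving a node $v$, except that $\inn((1,x)):=\alpha_1(x)$. The stations $(m,x)$ are called \emph{final}.

\begin{figure}[ht]
\begin{framed}
\noindent\textbf{Input:} Membership oracles for $A_1,\dots,A_m$ and a parameter $\eps\in(0,1)$.

\smallskip\noindent
Use the network of the iterate $z_t$ of \eqref{eq:agd}, computing its entries only when they are needed.
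\begin{enumerate}[noitemsep]
\item Perform $\lceil5/\eps\rceil$ independent trials of the following.
\begin{enumerate}[noitemsep]
\item Pick a uniform $x\in\cube$. With probability $\alpha_1(x)$, start a walk at $(1,x)$. Otherwise end the trial.
\item At a non-final node $v$, take each outgoing edge with probability equal to its load divided by $\max(\inn(v),\out(v))$. With the remaining probability, end the trial.
\item On reaching a final station, OUTPUT the points of the $m$ stations visited, and halt.
\end{enumerate}
\item If no trial reached a final station, FAIL.
\end{enumerate}
\end{framed}
\caption{\small\textbf{Adaptive Search for a Chain}}
\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:main}
The algorithm of Figure~\ref{fig:alg} makes $(nm/\eps)^{O(m^2n^{1/4}\eps^{-5/4})}$ queries, and anything it outputs is a chain. If the sets are $\eps$-linked, it outputs a chain with probability at least $2/3$.
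\end{theorem}

\noindent
We first derive our testers from this statement.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
In each case, we choose sets whose chains are violations of the property, and reject exactly when a chain is found. The tester is then one-sided. It remains to show that the sets are linked when $f$ is $\eps$-far.

For intersectingness, take $A_1=f^{-1}(1)$ and $A_2=\{\bar y:f(y)=1\}$. Choose a maximal collection of pairs $\{x,y\}$ of disjoint members of $f^{-1}(1)$, with no member in two pairs. (We allow $x=y=\emptyset$.) Setting $f$ to $0$ on these pairs makes it intersecting, so there are at least $\eps2^n/2$ of them. The chains $(x,\bar y)$ show that the sets are $(\eps/2)$-linked.

For $k$-monotonicity, take $m=k+1$ and $A_j=f^{-1}(j\bmod2)$. Choose a maximal collection of chains with no common points, and let $R$ be the set of points outside them. Let $\ell(x)$ be the greatest length of an increasing sequence in $\{y\in R:y\preceq x\}$ on which $f$ takes the values $1,0,1,\dots$, allowing length $0$. The function $\ell$ is monotone, and $\ell\le k$ by maximality. Hence $\ell\bmod2$ is $k$-monotone. It agrees with $f$ at every $x\in R$, since otherwise we could append $x$ to a longest sequence. So the chains cover at least $\eps2^n$ points, and the sets are $(\eps/(k+1))$-linked.

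With erasures, apply the last argument with $k=1$, leaving erased points out of $R$. Completing $f$ by $\ell$ gives a function that differs from the monotone function $\ell$ only on the chosen chains. So the sets are $(\eps/2)$-linked.
\end{proof}

\noindent
The next lemma collects what we need about upward moves.

\begin{lemma}\label{lem:U}
The following statements hold, both as written and with $U,\tU$ replaced by $U^*,\tU^*$.
\begin{enumerate}[noitemsep,label=(\alph*)]
\item $\|U\|\le2$ and $\|(I-T)U\|\le2\delta/\theta$.
\item If $g$ is monotone, then $\|Ug-g\|_1\le3\tau\|g\|$.
\item If $|\alpha|\le1$ pointwise, then $\|(U-\tU)\alpha\|\le5\tau$. Moreover, $\|\tU\one-\one\|\le6\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operator $U$ is the $n$th tensor power of an operator on one bit. In the orthonormal basis $(1,\chi)$, this factor is
\[
\frac1{\sqrt{1+\theta}}\begin{pmatrix}1+\theta/2&-\theta/2\\ \theta/2&1-\theta/2\end{pmatrix}
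=I+\theta\begin{pmatrix}0&-1/2\\1/2&-1\end{pmatrix}+O(\theta^2).
\]
The one-bit factor of $T_{1-\theta}^{-1}$ is $I+\theta\,\mathrm{diag}(0,1)+O(\theta^2)$. So the one-bit factor of $V=T_{1-\theta}^{-1}U$ is $I+\theta J+O(\theta^2)$ with $J$ antisymmetric, and it has norm $1+O(\theta^2)$. Hence $\|V\|\le e^{O(\tau^2)}\le2$, and $\|U\|\le2$. The eigenvalues of $(I-T)T_{1-\theta}$ are
\[
0\le\big(1-(1-\delta)^d\big)(1-\theta)^d\le\delta de^{-\theta d}\le\delta/\theta,
\]
which gives the second bound. For $U^*$, the same computation holds with $-J$ in place of $J$.

(b) For real $s$, we have $\E[h^s]=\cosh(\frac s2\ln(1+\theta))^n$, which lies between $1$ and $e^{s^2\tau^2/8}$. Thus
\begin{equation}\label{eq:h}
\|h^{\pm1}-\one\|^2\le e^{\tau^2/2}-1\le\tau^2\qquad\text{and}\qquad\E[h^{\pm4}]^{1/4}\le2 .
\end{equation}
Since $g$ is monotone, $Ug\le hg$ and $U^*g\ge g/h$ pointwise. Also $\E[Ug]=\ip g{1/h}$ and $\E[U^*g]=\ip gh$. Therefore
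\[
\|hg-Ug\|_1=\|U^*g-g/h\|_1=\ip g{h-1/h}\le2\tau\|g\|.
\]
Finally, $\|h^{\pm1}g-g\|_1\le\tau\|g\|$ by Cauchy-Schwarz.

(c) Let $\beta$ be the indicator of the complement of $W$. By Markov's inequality,
\[
\E[\beta]\le\theta^4\,\E[(|x|-n/2)^4]\le\theta^4n^2=\tau^4.
\]
Pointwise, $|(U-U_0)\alpha|\le U\beta+h\beta$. By (a), $\|U\beta\|\le2\tau^2$. By Cauchy-Schwarz and \eqref{eq:h}, $\|h\beta\|\le2\tau$. Adding $\|(U_0-\tU)\alpha\|\le\tau$ gives the first bound. The second follows from the first and \eqref{eq:h}. For $U^*$, replace $h$ by $1/h$.
\end{proof}

\noindent
We now show that linked sets admit a smooth routing of small norm.

\begin{lemma}\label{lem:exists}
If the sets are $\eps$-linked, there is $u\in\mathcal Z$ with $F(u)\le-\frac34\lambda\eps$ and $\|u\|^2\le17m\eps$.
\end{lemma}
\begin{proof}
Let $\alpha_j$ be the indicator of the $j$th points of the chains, scaled down so that $\E[\alpha_j]=\eps$. Then $0\le\alpha_j\le\one_{A_j}$ and $\|\alpha_j\|^2\le\eps$. The chains match the support of $\alpha_j$ upwards with that of $\alpha_{j+1}$, so $\ip{\alpha_j}g\le\ip{\alpha_{j+1}}g$ for every monotone $g$.

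Fix $j<m$ and let $\sigma=U^*\alpha_{j+1}-U\alpha_j$. By Lemma~\ref{lem:U}(a),
\[
\|\sigma\|\le4\sqrt\eps\qquad\text{and}\qquad\|(I-T)\sigma\|\le4\sqrt\eps\,\delta/\theta=4\tau.
\]
Write $\sigma=\partial w^j-g$ as in Lemma~\ref{lem:dp}, so that $\|w^j\|\le4\sqrt\eps$. The $\alpha_j$ take values in $[0,1]$, so Lemma~\ref{lem:U}(b) gives
\[
\|g\|^2=\ip{\alpha_j}{U^*g}-\ip{\alpha_{j+1}}{Ug}\le\ip{\alpha_j-\alpha_{j+1}}g+6\tau\|g\|\le6\tau\|g\|.
\]
Thus $\|g\|\le6\tau$. Since $T\partial w^j=T\sigma+Tg$, we can expand
\[
r_j=(\tU-U)\alpha_j-(\tU^*-U^*)\alpha_{j+1}+(\partial Sw^j-T\partial w^j)+Tg-(I-T)\sigma .
\]
By Lemma~\ref{lem:U}(c), \eqref{eq:S} and the bounds above, $\|r_j\|\le5\tau+5\tau+4\tau+6\tau+4\tau=24\tau$.

Let $u$ consist of these $\alpha_j$ and $w^j$. Then $\|u\|^2\le17m\eps$ and $F(u)\le288m\tau^2-\lambda\eps$. For small $c$, we have $288m\tau^2\le\eps^2/(256m)=\lambda\eps/4$.
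\end{proof}

\noindent
Conversely, any point of low objective value guides the walk to a final station.

\begin{lemma}\label{lem:walk}
If $z\in\mathcal Z$ and $F(z)\le-\lambda\eps/2$, then a trial in the network of $z$ reaches a final station with probability at least $\eps/4$.
\end{lemma}
\begin{proof}
Let $\mu=\E[\alpha_1]$, the probability that the walk starts. The hypothesis gives $\mu\ge\eps/2$ and $\sum_j\|r_j\|^2\le2\lambda\mu$. Hence
\begin{equation}\label{eq:res}
\sum_{j<m}\|r_j\|_1\le\sqrt{2m\lambda\mu}=\sqrt{\eps\mu/32}\le\mu/4 .
\end{equation}

We claim that the walk visits each node $v$ with probability at most $2^{-n}\inn(v)$. This holds with equality at the stations $(1,x)$. If it holds at a node, then each edge leaving that node is used with probability at most $2^{-n}$ times its load. The claim follows by induction in topological order. Consequently, the walk stops at a non-final node $v$ with probability at most $2^{-n}|\inn(v)-\out(v)|$.

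At the junction $[j,x]$, we have $\inn-\out=r_j(x)$. By \eqref{eq:res}, the walk stops at a junction with probability at most $\mu/4$. At a non-final station $(j,x)$, we have $\out=\alpha_j(x)\,(\tU^*\one)(x)$. Here $\inn$ equals $\alpha_j(x)\,(\tU\one)(x)$ if $j>1$, and $\alpha_1(x)$ if $j=1$. By Lemma~\ref{lem:U}(c), the walk stops at a non-final station with probability at most $12m\tau\le\eps/8\le\mu/4$. The network is acyclic, so the walk reaches a final station with probability at least $\mu/2\ge\eps/4$.
\end{proof}

\noindent
It remains to put the pieces together and count queries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\tU(y,x)>0$ only if $x\preceq y$, every edge of the network leads from a point to a superset of it. Every station $(j,x)$ that is visited has $\alpha_j(x)>0$, and so $x\in A_j$. Thus any output is a chain. It also follows that a walk has at most $n+2m$ steps.

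Suppose the sets are $\eps$-linked. By Lemmas~\ref{lem:agd} and \ref{lem:exists},
\[
F(z_t)\le-\frac34\lambda\eps+\frac{2L\cdot17m\eps}{t^2}\le-\frac34\lambda\eps+\frac{3400\,\eps^2}{10^6\,m}\le-\frac{\lambda\eps}2 .
\]
By Lemma~\ref{lem:walk}, all trials fail with probability at most $e^{-5/4}<1/3$.

Finally, call each number $\alpha_j(x)$ or $w^j_i(x)$ an \emph{entry} of a point. By the sparsity of $\tU$ and $\tT$, there is $D=O(n^3/\tau^2)$ such that each value $r_j(x)$ involves at most $D$ entries, and each entry occurs in at most $D$ such values. So each entry of $\nabla F(y)$ depends on at most $D^2$ entries of $y$. The projection $\Pi$ acts on each entry separately. It clips $w^j_i(x)$ at $0$, and it clips $\alpha_j(x)$ to the interval $[0,\one_{A_j}(x)]$, which costs one query.

Let $Q_s$ be the largest number of queries needed to compute a given entry of both $z_s$ and $v_s$. Then $Q_0=0$, and \eqref{eq:agd} gives $Q_{s+1}\le(D^2+1)Q_s+1$. Hence $Q_t=D^{O(t)}$. The loads of all edges at a node are determined by $O(D)$ entries of $z_t$. The total number of queries is therefore at most
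\[
\lceil5/\eps\rceil\cdot O\big((n+2m)D\big)\cdot D^{O(t)}=(nm/\eps)^{O(m^2n^{1/4}\eps^{-5/4})}. \qedhere
\]
\end{proof}

\end{document}
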